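\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Ends of contractible manifolds and uniformly positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct contractible open $4$-manifolds that are not homeomorphic to $\R^4$ and carry complete metrics of uniformly positive scalar curvature. Thus the characterization of $\R^3$ due to Chang, Weinberger and Yu fails in dimension four, and the tameness assumption in the theorem of Chodosh, Maximo and Mukherjee cannot be removed. There are continuum many examples. They are open subsets of $\R^4$, and their metrics have bounded geometry and linear volume growth. In every dimension at least five, we determine which towers of finitely presented groups occur at infinity in contractible manifolds of uniformly positive scalar curvature. The curvature condition turns out to impose no restriction on them.
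\end{abstract}

\section{Introduction}

This paper concerns the question of how far uniformly positive scalar curvature controls the end of an open manifold. When the scalar curvature of a complete spin manifold is uniformly positive outside a compact set, the Dirac operator has an index. Gromov and Lawson \cite{GL83} compared such indices by a relative index theorem. Bunke \cite{Bu} and Xie and Yu \cite{XY} extended the comparison to the $K$-theory of group $C^\ast$-algebras. Index theory also detects the fundamental group at infinity. Using it, Chang, Weinberger and Yu \cite{CWY} proved that $\R^3$ is the only contractible $3$-manifold with a complete metric of uniformly positive scalar curvature. Bessi\`eres, Besson and Maillot \cite{BBM}, in the case of bounded geometry, and Wang \cite{Wa}, in general, showed that every open orientable $3$-manifold with such a metric is a possibly infinite connected sum of spherical space forms and copies of $S^1\times S^2$.

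In high dimensions, Euclidean space cannot be characterized in this way. The complement of an acyclic, non-simply connected polyhedron in a large sphere is contractible but not Euclidean, as Newman \cite{Ne} observed. It has uniformly positive scalar curvature by the methods of Carr \cite{Ca} and Gajer \cite{Ga}. Their methods need codimension three, and in $S^4$ the only acyclic polyhedra of that codimension are trees. This leads to the following problem.

\begin{quote}
\emph{Is every contractible open $4$-manifold with a complete metric of uniformly positive scalar curvature homeomorphic to $\R^4$?}
\end{quote}

Chodosh, Maximo and Mukherjee \cite{CMM} combined $\mu$-bubbles with gauge theory to show that the answer is yes for tame manifolds, that is, for interiors of compact manifolds. They left the general case open. Sweeney \cite{Sw} obtained a related result for tame $5$-manifolds under a connectivity assumption. Other constructions of uniformly positive scalar curvature on open manifolds were given recently by Das \cite{Da}.

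We show that the answer is no, even under strong additional assumptions on the metric. We write $\kappa$ for the scalar curvature. A metric has \emph{bounded geometry} if its injectivity radius is bounded below and its curvature tensor and all of its covariant derivatives are bounded.

\begin{thma}
There are continuum many pairwise non-homeomorphic contractible open subsets of $\R^4$, each of which carries a complete Riemannian metric with $\kappa\geq1$, bounded geometry and linear volume growth.
\end{thma}

The examples are distinguished by the tower of fundamental groups of neighborhoods of infinity (see Section \ref{sec:ends}). We show that every tower of finitely generated free groups whose maps land in commutator subgroups occurs in dimension four (Theorem \ref{thm:free}). Example \ref{ex:first} is an explicit case, in which the end and the metric are periodic.

In higher dimensions we obtain a complete answer for towers of finitely presented groups.

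\begin{thmb}
Let $n\geq5$, and let $G_1\leftarrow G_2\leftarrow\cdots$ be a tower of finitely presented groups. The following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] The tower is realized at infinity by a contractible open $n$-manifold that carries a complete metric with $\kappa\geq1$.
\item[\textup{(b)}] The tower is realized at infinity by a contractible open manifold of dimension at least four.
\item[\textup{(c)}] The towers $H_1(G_i;\Z)$ and $H_2(G_i;\Z)$ are pro-trivial.
\end{enumerate}
\end{thmb}

A second construction needs no finiteness assumption on the groups. It starts from a contractible manifold $Z$, removes a neighborhood of a ray, and rotates what remains about its boundary. We call the result a \emph{spin} of $Z$ (see Section \ref{sec:spin}).

\begin{thmc}
Let $Z$ be a contractible open manifold of dimension $m\geq3$. Then a spin $X$ of $Z$ is a contractible open $(m+1)$-manifold that carries a complete metric with $\kappa\geq1$. If $Z$ is not simply connected at infinity, then neither is $X$. If $m\geq4$, then $X$ and $Z$ realize the same tower at infinity.
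\end{thmc}

In particular, a spin of the Whitehead manifold is another counterexample in dimension four, although the Whitehead manifold itself has no complete metric of uniformly positive scalar curvature.

The idea behind Theorem A is to replace Newman's polyhedron by an inverse limit of graphs. Such a limit can be acyclic and still carry a nontrivial tower of free groups. Curves of this kind go back to Case and Chamberlin \cite{CC}. The complement of the curve is an infinite union of compact shells, each lying between two nested handlebodies. We show that a shell arises from the \emph{disjoint union} of the two handlebodies by interior surgeries of codimension at least three. Such surgeries leave the boundary metrics unchanged, so metrics on different shells can be chosen independently and then glued. The only geometric inputs are the theorems of Gromov--Lawson, Schoen--Yau and Gajer recalled in Section \ref{sec:surgery}. We do not settle whether an exotic $\R^4$ can have uniformly positive scalar curvature.

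The paper is arranged as follows. Section \ref{sec:pre} collects background on ends and on surgery. Section \ref{sec:glue} contains the gluing theorem that produces all of our metrics. In Section \ref{sec:top} we compute the topology of the relevant complements. Section \ref{sec:app} proves Theorems A and B, and Section \ref{sec:spin} proves Theorem C. Two technical lemmas are deferred to the appendix.

\section{Preliminaries}\label{sec:pre}

All manifolds are smooth and all homology groups have integer coefficients. A metric on a compact manifold with boundary is always assumed to be a product near the boundary.

\subsection{The fundamental group at infinity}\label{sec:ends}

A general reference for this subsection is \cite{Gu}. A \emph{tower} $(G_i,\phi_i)$ is a sequence of groups with homomorphisms $\phi_i\colon G_{i+1}\to G_i$. It is \emph{pro-trivial} if for every $i$ the composite $G_j\to G_i$ is trivial for some $j>i$. Two towers $(G_i)$ and $(G_i')$ are \emph{pro-isomorphic} if, after passing to subsequences, there are homomorphisms
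\[ G_1\leftarrow G_1'\leftarrow G_2\leftarrow G_2'\leftarrow\cdots \]
such that the composite of any two consecutive ones is the given map of the corresponding tower.

A \emph{neighborhood of infinity} in a manifold $X$ is a subset whose complement has compact closure. Suppose that $X$ has one end, as every contractible open manifold of dimension at least two does. Choose a cofinal sequence $U_1\supset U_2\supset\cdots$ of connected neighborhoods of infinity and a proper ray $r$ with $r[i,\infty)\subset U_i$. The inclusions and the segments of $r$ make the groups $\pi_1(U_i,r(i))$ into a tower. We say that $X$ \emph{realizes} a given tower at infinity if, for some $r$, the two towers are pro-isomorphic. The manifold is \emph{simply connected at infinity} if its tower is pro-trivial. This does not depend on the choices, and it holds for $\R^n$ when $n\geq3$.

To tell manifolds apart we use an invariant that involves no base ray.

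\begin{definition}
A finite group $Q$ \emph{persists} in $X$ if some connected neighborhood of infinity has a regular covering with group $Q$ that stays connected over every smaller connected neighborhood of infinity.
\end{definition}

Homeomorphic manifolds have the same persistent groups. If $X$ realizes $(G_i,\phi_i)$, then by covering space theory $Q$ persists if and only if there are an index $i$ and a homomorphism $G_i\to Q$ such that
\begin{equation}\label{eq:persist}
G_j\to G_i\to Q\quad\text{is surjective for all } j\geq i.
\end{equation}

\subsection{Surgery and positive scalar curvature}\label{sec:surgery}

\begin{definition}
A compact $n$-manifold is a \emph{thin handlebody} if it has a handle decomposition in which every handle has index at most $n-3$. A surgery on an $n$-manifold is \emph{admissible} if it replaces a copy of $S^p\times D^{n-p}$ in the interior by $D^{p+1}\times S^{n-p-1}$, where $0\leq p\leq n-3$.
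\end{definition}

\begin{theorem}[Gromov--Lawson \cite{GL80}, Schoen--Yau \cite{SY}]\label{thm:GL}
Let $W'$ be obtained from a compact manifold $W$ by an admissible surgery. For every metric of positive scalar curvature on $W$, there is one on $W'$ that agrees with it near the boundary.
\end{theorem}

Indeed, the construction of \cite{GL80} changes the metric only near the surgery sphere.

\begin{theorem}[Gajer \cite{Ga}]\label{thm:gajer}
Every thin handlebody has a metric of positive scalar curvature that is a product near the boundary.
\end{theorem}

Gajer's theorem extends positive scalar curvature over the trace of a surgery of codimension at least three; a detailed proof is in \cite{Wal}. To get the form above, give each $0$-handle a torpedo metric. A handle of index $j$, with $1\leq j\leq n-3$, is then attached along a sphere of codimension $n-j\geq3$ in the boundary.

\section{A gluing theorem}\label{sec:glue}

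In this section we construct complete metrics on manifolds that are divided into compact pieces along boundaries of thin handlebodies. Throughout, $n\geq4$.

Let $N_1,N_2,\ldots$ be thin handlebodies of dimension $n$, and let $M$ be a closed $n$-manifold of positive scalar curvature, possibly empty. Suppose that
\begin{enumerate}
\item[(i)] $W_0$ is obtained from $M\sqcup N_1$ by finitely many admissible surgeries;
\item[(ii)] for $i\geq1$, $W_i$ is obtained from $N_i\sqcup N_{i+1}$ by finitely many admissible surgeries.
\end{enumerate}
Then $\partial W_0=\partial N_1$ and $\partial W_i=\partial N_i\sqcup\partial N_{i+1}$. Using these identifications we form
\[ X=W_0\cup_{\partial N_1}W_1\cup_{\partial N_2}W_2\cup\cdots. \]

\begin{theorem}\label{thm:glue}
The manifold $X$ has a complete metric with $\kappa\geq1$.

Suppose in addition that $X$ is connected, that all $N_i$ are copies of one manifold $N$, and that the $W_i$ with their boundary identifications are taken from a finite list. Then the metric can be chosen with bounded geometry and linear volume growth.
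\end{theorem}

\begin{proof}
By Theorem \ref{thm:gajer}, each $N_i$ has a metric of positive scalar curvature. Let $\gamma_i$ be the induced metric on $\partial N_i$. By Theorem \ref{thm:GL}, each $W_i$ has a metric $g_i$ of positive scalar curvature whose boundary metrics are $\gamma_i$ and $\gamma_{i+1}$ (only $\gamma_1$ when $i=0$).

Choose $t_0\geq t_1\geq\cdots>0$ so that $t_i^2g_i$ has scalar curvature at least $2$. Since $g_i$ is a product near the boundary, $t_i^2\gamma_{i+1}$ also has scalar curvature at least $2$. Between $W_i$ and $W_{i+1}$ insert a cylinder $[0,L_i]\times\partial N_{i+1}$ with the metric
\[ ds^2+f(s)^2\gamma_{i+1},\qquad f(s)=\chi_i(s/L_i). \]
Here $\chi_i$ is a smooth nonincreasing function on $[0,1]$ that equals $t_i$ near $0$ and $t_{i+1}$ near $1$. The scalar curvature of the cylinder is
\[ \frac{\kappa(\gamma_{i+1})}{f^2}-2(n-1)\frac{f''}{f}-(n-1)(n-2)\frac{(f')^2}{f^2}. \]
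The first term is at least $2$, because $f\leq t_i$. The other two are $O(L_i^{-2})$. We choose $L_i\geq1$ so large that the sum is at least $1$.

The metrics $t_i^2g_i$ and the cylinders fit together to give a smooth metric on $X$ with $\kappa\geq1$. A path that leaves every compact set crosses infinitely many of the cylinders, so it has infinite length. Hence the metric is complete.

Under the additional assumptions, use one metric on $N$ and one metric on each piece in the finite list. These glue without any rescaling, and one global rescaling gives $\kappa\geq1$. Only finitely many compact pieces occur and each has product collars, so the geometry is bounded. The pieces have bounded volume, and the distance between $\partial N_i$ and $\partial N_{i+1}$ is bounded above and below by positive constants. Therefore the volume grows linearly.
\end{proof}

The next lemma explains why shells between handlebodies satisfy (i) and (ii). It is a version, with prescribed boundary metric in view, of the passage to complements of regular neighborhoods studied in \cite{Ca,Ga}.

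\begin{lemma}\label{lem:shell}
Let $V$ be a compact $n$-manifold, $N$ a thin handlebody of dimension $n$, and $e\colon N\to\inte V$ an embedding. Then $V\setminus\inte e(N)$ is obtained from $V\sqcup N$ by finitely many admissible surgeries. The resulting identification of boundaries is the identity on $\partial V$ and is $e$ on $\partial N$.
\end{lemma}

\begin{proof}
Let $N'\subset N$ be the complement of an open collar, and write
\[ \emptyset=N^{0}\subset N^{1}\subset\cdots\subset N^{k}=N', \]
where $N^{l}$ is obtained from $N^{l-1}$ by attaching one handle, of index at most $n-3$. Define
\[ V_l=\big(V\setminus\inte e(N^{l})\big)\ \cup\ \big([0,1]\times\partial N^{l}\big)\ \cup\ \big(N\setminus\inte N^{l}\big), \]
where the cylinder is attached by $e$ at one end and by the identity at the other. Corners are smoothed as usual. Then $V_0=V\sqcup N$. The manifold $V_k$ is $V\setminus\inte e(N)$ with collars added along $e(\partial N)$, which gives the stated boundary identification.

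It remains to compare $V_{l-1}$ with $V_l$. Let $D^p\times D^{n-p}$ be the $l$-th handle, attached along $S^{p-1}\times D^{n-p}$. The manifold $V_{l-1}$ contains two copies of this handle, one in $V$ and one in $N$. They are joined by the cylinder over the attaching region. The union of these three parts is
\[ \big(D^p\cup([0,1]\times S^{p-1})\cup D^p\big)\times D^{n-p}\ \cong\ S^p\times D^{n-p}. \]
To obtain $V_l$, we remove this union and insert the cylinder over the new part of $\partial N^l$, namely
\[ [0,1]\times D^p\times S^{n-p-1}\ \cong\ D^{p+1}\times S^{n-p-1}. \]
This is a surgery on a $p$-sphere with $p\leq n-3$.
\end{proof}

\begin{corollary}\label{cor:complement}
Let $M$ be a closed $n$-manifold of positive scalar curvature. Let $N_1,N_2,\ldots\subset M$ be thin handlebodies of dimension $n$ with $N_{i+1}\subset\inte N_i$. Then $M\setminus\bigcap_iN_i$ has a complete metric with $\kappa\geq1$.
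\end{corollary}

\begin{proof}
Put $W_0=M\setminus\inte N_1$ and $W_i=N_i\setminus\inte N_{i+1}$. Their union is $M\setminus\bigcap_iN_i$. By Lemma \ref{lem:shell}, Theorem \ref{thm:glue} applies.
\end{proof}

\begin{remark}
The bound $n-3$ on the indices cannot be raised. Mazur's contractible $4$-manifold $N$ has handles of index at most $2$, and its double is $S^4$. It is the intersection of nested copies of itself in $S^4$, and its complement is diffeomorphic to $\inte N$. Since $\partial N$ is not simply connected, this complement has no complete metric with $\kappa\geq1$ by \cite{CMM}.
\end{remark}

\section{Complements of nested handlebodies}\label{sec:top}

We now take $M=S^n$ and determine the topology of the manifolds in Corollary \ref{cor:complement}.

\begin{proposition}\label{prop:top}
Let $N_1,N_2,\ldots\subset S^n$ be connected thin handlebodies of dimension $n$ with $N_{i+1}\subset\inte N_i$. Put $C=\bigcap_iN_i$ and $X=S^n\setminus C$.
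\begin{enumerate}
\item[\textup{(a)}] $X$ is simply connected, has one end, and is diffeomorphic to an open subset of $\R^n$.
\item[\textup{(b)}] Suppose that $\pi_1(N_i)\cong G_i$ and that the inclusion $N_{i+1}\subset N_i$ induces $\phi_i$, up to an inner automorphism of $G_i$. Then $X$ realizes the tower $(G_i,\phi_i)$ at infinity.
\item[\textup{(c)}] If every inclusion $N_{i+1}\subset N_i$ is zero on reduced homology, then $X$ is contractible.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that a thin handlebody $N$ lies in the interior of a connected manifold $V$ of the same dimension. Turning its handles upside down, we see that $V$ is obtained from $V\setminus\inte N$ by attaching handles of index at least $3$. Therefore
\begin{equation}\label{eq:pi1}
V\setminus\inte N\ \text{ is connected, and }\ \pi_1(V\setminus\inte N)\xrightarrow{\ \cong\ }\pi_1(V).
\end{equation}

(a) The manifold $X$ is the increasing union of the compact manifolds $S^n\setminus\inte N_j$, which are simply connected by \eqref{eq:pi1}. The sets $U_i=N_i\setminus C$ form a cofinal sequence of neighborhoods of infinity. Each $U_i$ is the increasing union of the manifolds $N_i\setminus\inte N_j$ with $j>i$. By \eqref{eq:pi1}, $U_i$ is connected and $\pi_1(U_i)\to\pi_1(N_i)$ is an isomorphism. Finally, $X$ embeds in $\R^n$ because $C$ is nonempty.

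(b) Choose base points $p_i\in\partial N_i$ and join $p_i$ to $p_{i+1}$ by a path in $W_i=N_i\setminus\inte N_{i+1}$. This path determines a homomorphism $\pi_1(N_{i+1},p_{i+1})\to\pi_1(N_i,p_i)$. Changing the path by a loop conjugates the homomorphism by the class of that loop. Since $\pi_1(W_i)\to\pi_1(N_i)$ is onto, we can choose the path so that the homomorphism is exactly $\phi_i$. The concatenation of these paths is a proper ray in $X$. For this ray, the isomorphisms $\pi_1(U_i)\cong\pi_1(N_i)$ identify the tower of $X$ with $(G_i,\phi_i)$.

(c) Consider the natural exact sequence
\[ 0\to\operatorname{Ext}(\widetilde H_{q-1}(N_i),\Z)\to\widetilde H^q(N_i)\to\operatorname{Hom}(\widetilde H_q(N_i),\Z)\to0. \]
Each inclusion induces zero on the two outer terms. Hence the restriction $\widetilde H^q(N_i)\to\widetilde H^q(N_{i+2})$ is zero. By Alexander duality,
\[ \widetilde H_q(X)=\varinjlim_i\widetilde H_q(S^n\setminus N_i)\cong\varinjlim_i\widetilde H^{n-q-1}(N_i)=0. \]
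So $X$ is simply connected and acyclic, and therefore contractible.
\end{proof}

Any sequence of low-dimensional complexes can be placed in this position.

\begin{lemma}\label{lem:realize}
Let $P_i$ be finite connected CW complexes of dimension at most $k$, with maps $f_i\colon P_{i+1}\to P_i$. If $n\geq2k+1$ and $n\geq k+3$, then there are thin handlebodies $N_i\subset S^n$ of dimension $n$, with $N_{i+1}\subset\inte N_i$, and homotopy equivalences $P_i\to N_i$ under which the inclusions correspond to the maps $f_i$ up to homotopy.
\end{lemma}

\begin{proof}
Up to homotopy equivalence, we may take the $P_i$ to be simplicial complexes of dimension at most $k$. Since $n\geq2k+1$, every map from $P_i$ into the interior of an $n$-manifold is homotopic to a piecewise linear embedding. A smooth regular neighborhood of the image has one handle of index $p$ for each $p$-simplex. It is thin because $k\leq n-3$. Let $N_1$ be such a neighborhood of $P_1$ in $S^n$. Given $N_i$, apply the same construction to the composite $P_{i+1}\to P_i\to\inte N_i$ to obtain $N_{i+1}$.
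\end{proof}

\section{Contractible manifolds with prescribed ends}\label{sec:app}

\subsection{Dimension four}

\begin{theorem}\label{thm:free}
Let $(G_i,\phi_i)$ be a tower of finitely generated free groups such that $\phi_i(G_{i+1})\subset[G_i,G_i]$ for all $i$. Then the tower is realized at infinity by a contractible open subset $X\subset\R^4$ that carries a complete metric with $\kappa\geq1$. If all the $G_i$ have the same rank, then $X$ and the metric can be chosen so that the metric has bounded geometry and linear volume growth.
\end{theorem}

\begin{proof}
Let $P_i$ be a wedge of circles with fundamental group $G_i$, and let $f_i$ induce $\phi_i$. Each $f_i$ is zero on reduced homology. The first assertion follows from Lemma \ref{lem:realize} with $k=1$ and $n=4$, Proposition \ref{prop:top} and Corollary \ref{cor:complement}.

For the second assertion, we factor the maps $\phi_i$ into steps taken from a finite list. Let every $G_i$ be the free group $F$ on $x_1,\ldots,x_r$. Let $\widehat F$ be the free group on $x_1,\ldots,x_r,y_1,\ldots,y_r$. Write $\iota\colon F\to\widehat F$ for the inclusion and $p\colon\widehat F\to F$ for the retraction that kills the $y_j$. The formulas
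\[ \alpha_i(x_j)=y_j\,\phi_i(x_j),\qquad\alpha_i(y_j)=x_j \]
define an automorphism of $\widehat F$. Evaluating on the generators gives
\begin{equation}\label{eq:factor}
\iota\,\phi_i\,p=(\iota p)\,\alpha_i\,(\iota p).
\end{equation}
The group $\operatorname{Aut}(\widehat F)$ is generated by the finitely many elementary Nielsen automorphisms. Let $\mathcal S$ consist of these, their inverses, and $\iota p$. By \eqref{eq:factor}, there are elements $\psi_1,\psi_2,\ldots$ of $\mathcal S$ and indices $1=k_1<k_2<\cdots$ such that
\[ \psi_{k_i}\psi_{k_i+1}\cdots\psi_{k_{i+1}-1}=\iota\,\phi_i\,p\qquad\text{for all }i. \]

Let $N\subset S^4$ be a regular neighborhood of a wedge of $2r$ circles, so that $\pi_1(N)=\widehat F$. For each $\psi\in\mathcal S$ there is an embedding $e_\psi\colon N\to\inte N$ that induces $\psi$ up to an inner automorphism. To see this, embed the wedge in $\inte N$ in the required homotopy class. A regular neighborhood of the image is an orientable $4$-manifold consisting of one $0$-handle and one $1$-handle for each circle. It is therefore diffeomorphic to $N$, by a diffeomorphism that matches the corresponding generators.

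Fix one such embedding for each $\psi\in\mathcal S$, and put
\[ N_1=N,\qquad N_{k+1}=e_{\psi_1}\circ\cdots\circ e_{\psi_k}(N),\qquad X=S^4\setminus\bigcap_kN_k. \]
The shell $N_k\setminus\inte N_{k+1}$ is a copy of $N\setminus\inte e_{\psi_k}(N)$, so the shells come from a finite list. Lemma \ref{lem:shell} and Theorem \ref{thm:glue} give a complete metric on $X$ with $\kappa\geq1$, bounded geometry and linear volume growth.

Now apply Proposition \ref{prop:top} to the subsequence $N_{k_i}$, which has the same intersection. The maps $\iota\phi_ip$ vanish on first homology, so $X$ is contractible. Moreover, $X$ realizes the tower $(\widehat F,\iota\phi_ip)$. Since $p\iota$ is the identity, the maps
\[ \widehat F\xleftarrow{\ \iota\phi_1\ }F\xleftarrow{\ p\ }\widehat F\xleftarrow{\ \iota\phi_2\ }F\xleftarrow{\ p\ }\cdots \]
show that this tower is pro-isomorphic to $(F,\phi_i)$.
\end{proof}

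\begin{example}\label{ex:first}
Let $F$ be the free group on $a$ and $b$, and define
\[ \phi(a)=aba^{-1}b^{-1},\qquad\phi(b)=ab^{-1}a^{-1}b. \]
The words $\phi(a)\phi(b)$ and $\phi(b)\phi(a)$ are reduced and distinct. So the image of $\phi$ is a nonabelian subgroup of $F$ with two generators, and is free of rank two. Since $F$ is Hopfian, $\phi$ is injective.

Let $N\subset S^4$ be a regular neighborhood of a figure eight, and let $e\colon N\to\inte N$ be an embedding that induces $\phi$. Then
\[ X=S^4\setminus\bigcap_{k\geq0}e^k(N) \]
is contractible and realizes the tower $F\xleftarrow{\phi}F\xleftarrow{\phi}\cdots$. All maps in this tower are injective, so $X$ is not simply connected at infinity and is not homeomorphic to $\R^4$. All the shells are copies of $N\setminus\inte e(N)$. Hence Theorem \ref{thm:glue} gives a complete metric on $X$ with $\kappa\geq1$ that is periodic on the end.
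\end{example}

\begin{proof}[\textbf{Proof of Theorem A}]
Let $F$ be the free group on two generators, and let $Q_m$ be the alternating group on $m+4$ letters, for $m\geq1$. These groups are nonabelian, simple and pairwise non-isomorphic, and each is a quotient of $F$.

Let $S$ be any set of positive integers. By Lemma \ref{lem:hall}, for each $i$ there is a homomorphism $\phi_i\colon F\to[F,F]$ such that, for every $m\leq i$ and every surjection $\rho\colon F\to Q_m$,
\begin{equation}\label{eq:select}
\rho\circ\phi_i=\begin{cases}\rho&\text{if }m\in S,\\ \text{the trivial homomorphism}&\text{if }m\notin S.\end{cases}
\end{equation}
Let $X_S$ be the manifold with bounded geometry that Theorem \ref{thm:free} associates to the tower with groups $G_i=F$ and maps $\phi_i$.

If $m\in S$, then by \eqref{eq:select} any surjection $G_m\to Q_m$ satisfies \eqref{eq:persist}. So $Q_m$ persists in $X_S$. Suppose instead that $m\notin S$ and that some $G_i\to Q_m$ satisfies \eqref{eq:persist}. For $j\geq\max\{i,m\}$ the composite $G_j\to Q_m$ is onto. Then $G_{j+1}\to Q_m$ is trivial by \eqref{eq:select}, which is a contradiction.

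Thus $S$ is the set of all $m$ for which $Q_m$ persists in $X_S$. Different sets $S$ therefore give non-homeomorphic manifolds.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[\textbf{Proof of Theorem B}]
Clearly (a) implies (b).

Assume (b), and let $Z$ be a contractible open manifold of dimension $m\geq4$ that realizes the tower. Exhaust $Z$ by compact submanifolds $\Omega_i$ of codimension zero such that $V_i=Z\setminus\inte\Omega_i$ is connected and $\Omega_i\subset\Omega_{i+1}$ is null-homotopic. For $q=1,2$, contractibility, excision and Lefschetz duality give
\[ H_q(V_i)\cong H_{q+1}(Z,V_i)\cong H_{q+1}(\Omega_i,\partial\Omega_i)\cong H^{m-q-1}(\Omega_i). \]
Under these isomorphisms, the map $H_q(V_{i+1})\to H_q(V_i)$ becomes the restriction from $\Omega_{i+1}$ to $\Omega_i$. This restriction is zero, because $m-q-1\geq1$. For $q=1,2$ the natural map $H_q(V_i)\to H_q(\pi_1(V_i))$ is surjective. So the towers $H_q(\pi_1(V_i))$ are pro-trivial. Pro-triviality is preserved by pro-isomorphism, and (c) follows.

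Assume (c). After passing to a subsequence, every $\phi_i\colon G_{i+1}\to G_i$ is zero on $H_1$ and on $H_2$. Let $P_i$ be the $2$-complex of a finite presentation of $G_i$. By Lemma \ref{lem:hopf}, $\phi_i$ is induced by a map $f_i\colon P_{i+1}\to P_i$ that is zero on reduced homology. Since $n\geq5$, Lemma \ref{lem:realize} applies with $k=2$ and gives nested thin handlebodies $N_i\subset S^n$. By Proposition \ref{prop:top}, the manifold $S^n\setminus\bigcap_iN_i$ is contractible and realizes the tower. By Corollary \ref{cor:complement}, it has a complete metric with $\kappa\geq1$.
\end{proof}

Applying Theorem B to a constant tower gives the following.

\begin{corollary}
Let $G$ be a finitely presented group with $H_1(G)=H_2(G)=0$. For every $n\geq5$, there is a contractible open subset of $\R^n$ with stable fundamental group $G$ at infinity that carries a complete metric with $\kappa\geq1$.
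\end{corollary}

\section{Spinning}\label{sec:spin}

In this section we prove Theorem C. The construction is the open analogue of Artin's spinning of knots. For closed manifolds, B\'erard-Bergery \cite{BB} showed that a circle action with a fixed component of codimension two yields positive scalar curvature. Here completeness and the uniform bound will come from Theorem \ref{thm:glue}.

Let $Z$ be a contractible open manifold of dimension $m\geq3$, and put $n=m+1$. Exhaust $Z$ by compact connected submanifolds $\Omega_i\subset\inte\Omega_{i+1}$ of codimension zero such that $V_i=Z\setminus\inte\Omega_i$ is connected. Since $H_1(Z)=0$, the Mayer--Vietoris sequence shows that $\partial\Omega_i$ is connected. Put
\[ A_0=\Omega_1,\qquad A_i=\Omega_{i+1}\setminus\inte\Omega_i\quad(i\geq1). \]
Every component of $A_i$ meets $\partial\Omega_{i+1}$, so $A_i$ is connected.

Choose a properly embedded ray that starts in $\inte\Omega_1$ and crosses each $\partial\Omega_i$ exactly once, transversally. Remove an open tubular neighborhood of the ray that meets each $\partial\Omega_i$ in a disk. The result is a manifold $Z^\circ$ with $\partial Z^\circ\cong\R^{m-1}$. For a subset $A\subset Z$, write $A^\circ=A\cap Z^\circ$.

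\begin{definition}
A \emph{spin} of $Z$ is the $n$-manifold
\[ X=\partial(Z^\circ\times D^2)=(Z^\circ\times S^1)\cup(\partial Z^\circ\times D^2) \]
obtained from these choices.
\end{definition}

\begin{proof}[\textbf{Proof of Theorem C}]
\emph{Contractibility.} The manifold $Z$ is obtained from $Z^\circ$ by attaching a half-space along $\partial Z^\circ$. So $Z^\circ$ is a deformation retract of $Z$ and is contractible. Hence $\partial Z^\circ\times S^1\subset Z^\circ\times S^1$ is a homotopy equivalence. It follows that $X$ deformation retracts to $\partial Z^\circ\times D^2$, which is contractible.

\emph{The metric.} The manifold $\Sigma_i=(\partial\Omega_i)^\circ$ is connected, has dimension $m-1$ and has nonempty boundary. It therefore has a handle decomposition with indices at most $m-2=n-3$. So $N_i=\Sigma_i\times D^2$ is a thin handlebody of dimension $n$. Put $\Sigma_0=N_0=\emptyset$.

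The $m$-manifold $A_i^\circ$ is connected. Its boundary consists of $\Sigma_i\sqcup\Sigma_{i+1}$ and the part lying in $\partial Z^\circ$, and both are nonempty. Cancelling handles of index $0$ and $m$, we can build $A_i^\circ$ from a collar on $\Sigma_i\sqcup\Sigma_{i+1}$ by attaching handles of indices between $1$ and $m-1=n-2$. Thus $A_i^\circ\times D^2$ is built from a collar on $N_i\sqcup N_{i+1}$ by handles of the same indices. The rest of its boundary,
\[ W_i=\partial(A_i^\circ\times D^2)\setminus\inte(N_i\sqcup N_{i+1}), \]
is consequently obtained from $N_i\sqcup N_{i+1}$ by surgeries on spheres of dimensions between $0$ and $n-3$. The manifold $X$ is the union of the $W_i$ along the $\partial N_i$. Theorem \ref{thm:glue}, with $M=\emptyset$, gives a complete metric with $\kappa\geq1$.

\emph{The end.} Put $T_i=V_i\cap\partial Z^\circ\cong S^{m-2}\times[0,\infty)$. This set is connected, since $m\geq3$. The sets
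\[ U_i=(V_i^\circ\times S^1)\cup(T_i\times D^2) \]
form a cofinal sequence of neighborhoods of infinity in $X$. By van Kampen's theorem, $\pi_1(U_i)$ is the pushout of
\[ \pi_1(V_i^\circ)\times\Z\ \longleftarrow\ \pi_1(T_i)\times\Z\ \longrightarrow\ \pi_1(T_i), \]
which is $\pi_1(V_i^\circ)$. The ray has codimension $m-1$ in $Z$. By general position, $\pi_1(V_i^\circ)\to\pi_1(V_i)$ is surjective for $m\geq3$ and bijective for $m\geq4$.

We take base rays in $\partial Z^\circ$. Then the maps $\pi_1(U_i)\to\pi_1(V_i)$ commute with the maps of the two towers. A levelwise quotient of a pro-trivial tower is pro-trivial, which gives the assertion about simple connectivity at infinity. For $m\geq4$ the two towers are isomorphic.
\end{proof}

Our four-dimensional examples are all recognized by their fundamental groups at infinity. We end with two problems that these constructions do not reach.

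\begin{question}
Does some exotic $\R^4$ carry a complete metric of uniformly positive scalar curvature?
\end{question}

It is shown in \cite{CMM} that uncountably many of them do not.

\begin{question}
Can a contractible open $4$-manifold with a complete metric of uniformly positive scalar curvature have a nontrivial stable fundamental group at infinity?
\end{question}

\appendix

\section{Technical lemmas}

The first lemma rests on a classical observation of P.~Hall \cite{Ha} about products of simple groups, whose proof we include.

\begin{lemma}\label{lem:hall}
Let $F$ be a finitely generated free group. Let $Q_1,\ldots,Q_i$ be pairwise non-isomorphic finite nonabelian simple groups, and let $S$ be a set of positive integers. Then there is a homomorphism $\phi\colon F\to[F,F]$ with the following property. For every $m\leq i$ and every surjection $\rho\colon F\to Q_m$, the composite $\rho\circ\phi$ equals $\rho$ if $m\in S$ and is trivial if $m\notin S$.
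\end{lemma}

\begin{proof}
There are only finitely many normal subgroups $K_1,\ldots,K_l$ of $F$ with quotient isomorphic to one of the $Q_m$. We claim that $F\to\prod_jF/K_j$ is onto.

By induction, suppose that $F/K\cong\prod_{j<l}F/K_j$, where $K=\bigcap_{j<l}K_j$. If $K\subset K_l$, then $K_l/K$ is a maximal normal subgroup of a product of nonabelian simple groups. It is then the kernel of one of the projections, so $K_l=K_j$ for some $j<l$, which is false. Hence $KK_l=F$, and $F\to F/K\times F/K_l$ is onto. This proves the claim.

The product is a perfect group, so $[F,F]$ also maps onto it. For each free generator $x$, we can therefore choose $\phi(x)\in[F,F]$ with
\[ \phi(x)\equiv\begin{cases}x\pmod{K_j}&\text{if }F/K_j\cong Q_m\text{ with }m\in S,\\ 1\pmod{K_j}&\text{otherwise.}\end{cases} \]
The kernel of any surjection $F\to Q_m$ is one of the $K_j$, so $\phi$ has the required property.
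\end{proof}

\begin{lemma}\label{lem:hopf}
Let $P'$ and $P$ be finite connected $2$-complexes, and let $\phi\colon\pi_1(P')\to\pi_1(P)$ be a homomorphism that induces zero on the first and second group homology. Then $\phi$ is induced by a map $P'\to P$ that is zero on reduced homology.
\end{lemma}

\begin{proof}
Since $P'$ is two-dimensional, $\phi$ is induced by a cellular map $f$. This map is zero on $H_1$. By Hopf's exact sequence
\[ \pi_2(P)\xrightarrow{\ h\ }H_2(P)\to H_2(\pi_1(P))\to0, \]
the image of $f_*\colon H_2(P')\to H_2(P)$ lies in the image of the Hurewicz map $h$.

The group $H_2(P')$ is the kernel of the cellular boundary map $C_2(P')\to C_1(P')$. It is therefore free, and it is a direct summand of $C_2(P')$. So there is a homomorphism $\lambda\colon C_2(P')\to\pi_2(P)$ with $h\lambda=f_*$ on $H_2(P')$.

Alter $f$ in the interior of each $2$-cell $c$ by adding a sphere that represents $-\lambda(c)$. This does not change $f$ on the $1$-skeleton, so the new map still induces $\phi$. On $H_2(P')$ it induces $f_*-h\lambda=0$.
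\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} L.~B\'erard-Bergery, \emph{Scalar curvature and isometry group}, in Spectra of Riemannian Manifolds, Kaigai Publications, Tokyo, 1983, 9--28.

\bibitem{BBM} L.~Bessi\`eres, G.~Besson and S.~Maillot, \emph{Ricci flow on open $3$-manifolds and positive scalar curvature}, Geom. Topol. 15 (2011), 927--975.

\bibitem{Bu} U.~Bunke, \emph{A $K$-theoretic relative index theorem and Callias-type Dirac operators}, Math. Ann. 303 (1995), 241--279.

\bibitem{Ca} R.~Carr, \emph{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc. 307 (1988), 63--74.

\bibitem{CC} J.~H.~Case and R.~E.~Chamberlin, \emph{Characterizations of tree-like continua}, Pacific J. Math. 10 (1960), 73--84.

\bibitem{CWY} S.~Chang, S.~Weinberger and G.~Yu, \emph{Taming $3$-manifolds using scalar curvature}, Geom. Dedicata 148 (2010), 3--14.

\bibitem{CMM} O.~Chodosh, D.~Maximo and A.~Mukherjee, \emph{Complete Riemannian $4$-manifolds with uniformly positive scalar curvature}, arXiv:2407.05574.

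\bibitem{Da} A.~Das, \emph{Some constructions of uniformly positive scalar curvature metrics on open manifolds}, arXiv:2606.19619.

\bibitem{Ga} P.~Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. 5 (1987), 179--191.

\bibitem{GL80} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem{GL83} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem{Gu} C.~R.~Guilbault, \emph{Ends, shapes, and boundaries in manifold topology and geometric group theory}, in Topology and Geometric Group Theory, Springer Proc. Math. Stat. 184, 2016, 45--125.

\bibitem{Ha} P.~Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. 7 (1936), 134--151.

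\bibitem{Ne} M.~H.~A.~Newman, \emph{Boundaries of ULC sets in Euclidean $n$-space}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 193--196.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183.

\bibitem{Sw} P.~Sweeney Jr., \emph{Positive curvature conditions on contractible manifolds}, preprint, 2025.

\bibitem{Wal} M.~Walsh, \emph{Metrics of positive scalar curvature and generalised Morse functions, Part I}, Mem. Amer. Math. Soc. 209 (2011), no.~983.

\bibitem{Wa} J.~Wang, \emph{Topology of $3$-manifolds with uniformly positive scalar curvature}, arXiv:2212.14383.

\bibitem{XY} Z.~Xie and G.~Yu, \emph{A relative higher index theorem, diffeomorphisms and positive scalar curvature}, Adv. Math. 250 (2014), 35--73.

\end{thebibliography}

\end{document}
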